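# An elementary proof of the sharp escape-probability bounds for vertex-transitive graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tessera and Tointon proved sharp bounds on the probability that simple random walk on a vertex-transitive graph leaves a ball before returning to its centre. Their proof rests on the Breuillard–Green–Tao theorem on approximate groups and on several papers refining it. We give a short proof that uses no structure theorem. The new ingredient is a length function on the automorphism group, built from the minimiser of a quadratic energy, in which commutators of short elements are much shorter.

## 1. Introduction

Let $\Gamma$ be a connected, locally finite, vertex-transitive graph with vertex set $V$, metric $d$, degree $\Delta$ and diameter $L\le\infty$. Fix a vertex $o$. Write $B(r)$ for the closed ball of real radius $r$ about $o$, and $\beta(r)=|B(r)|$. Let $\mathbb P[x\to Y]$ be the probability that simple random walk from $x$ hits $Y$ before returning to $x$. The notation $a\ll b$ means $a\le Cb$ for a constant $C$.

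We prove the main theorem of Tessera and Tointon [9, Theorem 1.2] and its version for finite graphs [9, Theorem 1.8].

**Theorem 1.** *The following hold with absolute implied constants.*

*(a) For every integer $1\le r<L$,*
$$\min\Big\{1,\frac{\beta(r)}{\Delta r^2\log r}\Big\}\ll \mathbb P[o\to V\setminus B(r)]\ll\frac{\beta(r)}{r^2}.$$

*(b) If $2\le |V|<\infty$, then*
$$\min\Big\{1,\frac{|V|}{\Delta L^2\log(|V|/\Delta)}\Big\}\ll\min_{x\ne y}\mathbb P[x\to y]\ll\frac{|V|}{L^2}.$$

For $r=1$ the minimum in (a) is read as $1$. Part (a) is a finitary form of Varopoulos's theorem that transitive graphs of superquadratic growth are transient. Part (b) confirms a conjecture of Benjamini and Kozma [1].

The difficulty is to show that slow growth at one scale persists at all larger scales, uniformly in the degree.

**Theorem 2.** *For each $\alpha\in(1,3)$ there is $\varepsilon>0$ such that, if $\beta(n)\le\varepsilon n^\alpha\beta(1)$ for a positive integer $n$, then*
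$$\beta(r)\ll_\alpha (r/n)^{\lfloor\alpha\rfloor}\beta(n)\qquad\text{for all } r\ge n.$$

### Previous work

The only earlier proof of Theorem 1 that I know is that of [9]. It quotes a stronger form of Theorem 2 from [10]. That result builds on the theory of nilprogressions [11], a finitary structure theorem for transitive graphs [12], and the Breuillard–Green–Tao theorem [2]. The last of these uses ultraproducts and the solution of Hilbert's fifth problem, and is ineffective. The proof in [9] then passes from growth to isoperimetry, following [3], and from isoperimetry to resistance, following [1].

The shorter proofs of Gromov's polynomial growth theorem do not supply the missing input. Those of Kleiner [4] and Ozawa [6] are asymptotic, and that of Shalom and Tao [7] needs a bound on $\beta(n)$ rather than on $\beta(n)/\beta(1)$.

### What is new

The two theorems are known, and the contribution is their proof, which has four steps.

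1. An energy minimiser gives a length function that contracts commutators (§2). This replaces approximate groups, Hilbert's fifth problem, and the theorems of Gromov and Trofimov.
2. An element of least positive length is essentially central. Factoring it out lowers the growth exponent by almost one, which leads to an abelian group (§3).
3. An exchange argument in that abelian group proves Theorem 2 (§4).
4. A random path turns growth into escape probability, without isoperimetry (§5).

All constants are effective. Besides linear algebra, we use only two textbook facts, Dirichlet's principle and the mass-transport principle, both stated in §5. We do not reprove the further results of [9] on $p$-resistance, isoperimetry, locality, or the endpoint hypothesis $\beta(n)\le\varepsilon n^3\beta(1)$.

Several ideas are borrowed. Properties (b) and (c) of Lemma 3 are those of a Gleason metric [8]. Taking a shortest element goes back to Bieberbach and Frobenius, and factoring it out is also the strategy of [2]. The spectral cut-off in §2 is modelled on the Peter–Weyl theorem and the Davis–Kahan perturbation bound. The exchange argument imitates Carathéodory's theorem. Random paths are a standard tool [5, Chapter 2], and the case distinction for non-unimodular graphs adapts one in [9, §5].

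### Notation

Throughout, $G$ is a group acting transitively on $\Gamma$ by automorphisms, not necessarily faithfully. We write $|g|=d(o,go)$, $(gf)(x)=f(g^{-1}x)$ and $[g,h]=g^{-1}h^{-1}gh$. Placing disjoint unit balls along a geodesic gives
$$\beta(n)\ge n\beta(1)/3\qquad\text{for integers }1\le n\le L.\tag{1}$$

## 2. A length function that contracts commutators

Suppose that $R\ge1$ and $\beta(13R)\le K\beta(R)$. In this section constants depend only on $K$. Rescale distance and counting measure by
$$\rho=\frac dR,\qquad \int f=\frac1{\beta(R)}\sum_{x\in V}f(x).$$
Norms and inner products are those of real $L^2$ for this measure, on which $G$ acts by isometries. The ball $B(13R)$ has measure at most $K$.

**Lemma 3.** *There are a constant $c>0$ and a set $F$ of $O(1)$ functions, each supported in $B(13R)$, bounded by $O(1)$ and $O(1)$-Lipschitz for $\rho$, such that*
$$\ell(g)=\max_{f\in F}\|gf-f\|$$
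*has the following properties.*

*(a) If $\ell(g)\le c$, then $|g|\le12R$.*

*(b) If $\ell(g),\ell(h)\le c$, then $\ell([g,h])\ll\ell(g)\ell(h)$.*

*(c) If $k$ is a positive integer and $k\ell(g)\le c$, then $\ell(g^k)\gg k\ell(g)$.*

Clearly $\ell(g^{-1})=\ell(g)$ and $\ell(gh)\le\ell(g)+\ell(h)$. Also, $\ell$ takes only finitely many values, because $\langle gf,f\rangle$ does so when $f$ has finite support.

*Proof.* We construct $F$ so that $\ell$ is controlled by matrix coefficients:
$$\ell(g)\ll\kappa(g):=\max_{f,f'\in F}|\langle gf-f,f'\rangle|\qquad\text{for all }g\in G.\tag{2}$$

**Step 1: the minimiser.** For $u\ge0$ with $\int u=1$, put
$$U(x)=\int\rho(x,y)u(y)\,dy,\qquad I(u)=\int(U+u)u.$$
The indicator of $B(R)$ has $I\le3$. If $I(u)\le3$, then $U\le3$ at some vertex, and after translating $u$ we may assume $U(o)\le3$. The densities with $U(o)\le3$ form a compact set under pointwise convergence, by Markov's inequality and the finiteness of balls. By Fatou's lemma, $I$ therefore attains its global minimum $\lambda\le3$ at some $u$ with $U(o)\le3$. Fix this $u$.

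Moving a little mass from $x\in\operatorname{supp}u$ to any vertex $y$ shows that $(U+u)(x)\le(U+u)(y)$. So $U+u$ equals its minimum throughout $\operatorname{supp}u$, and that minimum is $\int(U+u)u=\lambda$. Hence
$$u=(\lambda-U)_+.\tag{3}$$
By the triangle inequality, $U$ is $1$-Lipschitz and $\rho(x,y)\le U(x)+U(y)$. Thus $u$ is $1$-Lipschitz and at most $3$, and its support lies in $B(6R)$ and has $\rho$-diameter at most $6$. By Cauchy–Schwarz, $\|u\|^2\ge1/K$.

**Step 2: the set $F$.** Let $\chi=\min\{1,(10-U)_+\}$. This function is $1$-Lipschitz and equals $1$ where $U\le9$. Its support lies in $B(13R)$ and has $\rho$-diameter at most $20$. Let $A$ be the self-adjoint, finite-rank integral operator with kernel
$$\chi(x)\rho(x,y)\chi(y).$$
The kernel is bounded by $20$ and is $21$-Lipschitz in each variable. In particular, the squares of the eigenvalues of $A$ sum to at most $(20K)^2$.

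So only $O(1)$ eigenvalues have modulus at least $1/4$. Choose an interval $(\theta-\eta,\theta)\subset[\frac14,\frac12]$, with $\eta\gg1$, that contains the modulus of no eigenvalue. Let $E$ be an orthonormal eigenbasis for the eigenvalues of modulus at least $\theta$, and let $P$ be the orthogonal projection onto its span. On $\ker P$, the operator $A$ has norm at most $\theta-\eta\le\frac12$.

Set $F=E\cup\{u\}$. If $f\in E$ has eigenvalue $\sigma$, the identity $f=\sigma^{-1}Af$ gives the required support, size and Lipschitz bounds. Since $|E|\ll1$,
$$\|P(gf-f)\|\ll\kappa(g)\qquad(f\in F).\tag{4}$$

**Step 3: proof of (2).** If $u$ and $gu$ have disjoint supports, then $\kappa(g)\ge\|u\|^2\gg1$, and (2) is trivial. Suppose the supports meet, and put $v=gu-u$. Then $U\le9$ on $\operatorname{supp}v$, so $\chi=1$ there. By invariance of $\rho$,
$$(gU-U)(x)=\int\rho(x,y)v(y)\,dy.\tag{5}$$
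On $\operatorname{supp}v$ the right side equals $Av$. Equation (3) gives $|v|\le|gU-U|$, so $|v|\le|Av|$ pointwise. Therefore
$$\|v\|\le\|Av\|\le\|A\|\,\|Pv\|+\tfrac12\|v\|.$$
By (4), $\|gu-u\|=\|v\|\ll\kappa(g)$.

It remains to treat the eigenfunctions. The set $W=\operatorname{supp}\chi\cup\operatorname{supp}g\chi$ contains $\operatorname{supp}v$, has measure at most $2K$, and has $\rho$-diameter at most $40$. By (5), on $W$ we have
$$|g\chi-\chi|\le|gU-U|\le40\int|v|\ll\kappa(g).$$
The operator $gAg^{-1}$ is obtained from $A$ by replacing $\chi$ with $g\chi$. So the kernel of $gAg^{-1}-A$ is supported on $W\times W$ and is $O(\kappa(g))$. Hence $\|Ag-gA\|\ll\kappa(g)$.

Let $f\in E$ have eigenvalue $\sigma$. The operator $A-\sigma$ commutes with $P$ and is bounded below by $\eta$ on $\ker P$. Thus
$$\eta\|(1-P)gf\|\le\|(A-\sigma)gf\|=\|(Ag-gA)f\|\ll\kappa(g).$$
Since $(1-P)f=0$, this and (4) give $\|gf-f\|\ll\kappa(g)$. This proves (2).

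**Step 4: the three properties.** If $\ell(g)^2<2/K$, the supports of $u$ and $gu$ meet. This gives (a).

For (b), let $b=[g,h]$ and $f,f'\in F$. Then $\|(gh-hg)f\|\le\ell(b)$, and
$$\langle bf-f,f'\rangle=\langle(gh-hg)f,f'\rangle+\langle(gh-hg)f,(hg-1)f'\rangle.$$
We have $gh-hg=(g-1)(h-1)-(h-1)(g-1)$, and
$$|\langle(g-1)(h-1)f,f'\rangle|=|\langle(h-1)f,(g^{-1}-1)f'\rangle|\le\ell(g)\ell(h),$$
with the same bound when $g$ and $h$ are exchanged. So (2) gives
$$\ell(b)\ll\kappa(b)\le2\ell(g)\ell(h)+2c\,\ell(b).$$
For small $c$ the last term can be absorbed on the left, proving (b).

For (c), observe that
$$\langle g^kf-f,f'\rangle=\sum_{i=0}^{k-1}\langle gf-f,g^{-i}f'\rangle$$
differs from $k\langle gf-f,f'\rangle$ by at most $k^2\ell(g)^2$. Hence
$$\ell(g^k)\gg\kappa(g^k)\ge k\kappa(g)-ck\ell(g).$$
By (2), this is $\gg k\ell(g)$ for small $c$. ∎

## 3. Subcubic growth gives an abelian group

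Call a subgroup $\Lambda\le G$ *$r$-dense* if every vertex is within distance $r$ of the orbit $\Lambda o$.

**Proposition 4.** *For each $\alpha\in(0,3)$ there is $\delta=\delta(\alpha)\in(0,1)$ with the following property. If $\beta(n)\le\delta n^\alpha\beta(1)$ for a positive integer $n$, then there are subgroups $H\trianglelefteq\Lambda\le G$ such that $\Lambda$ is $n$-dense, $Ho\subset B(n)$, and $\Lambda/H$ is abelian. One can take $\Lambda$ cyclic if $\alpha<2$, and trivial if $\alpha<1$.*

*Proof.* We induct on $\lfloor\alpha\rfloor$. If $\alpha<1$, take $\delta=1/4$. Then (1) forces $L<n$, so the trivial subgroup works.

Let $\alpha\ge1$, and fix $\alpha'$ with $\alpha-1<\alpha'<\lfloor\alpha\rfloor$. We choose a small $t>0$ depending only on $\alpha$, with $n'=1/(12t)$ an integer, and then choose $\delta$ small in terms of $t$. Since $n\ge\delta^{-1/\alpha}$, we may assume that $n$ is large in terms of $t$. Implied constants do not depend on $t$ or $\delta$.

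It suffices to treat the least $n$ satisfying the hypothesis. Then $\beta(r)\ge(r/n)^\alpha\beta(n)$ for all integers $1\le r\le n$. Packing disjoint balls into $B(n)$ gives the following bound.

> **(P)** If $1/n\le s\le1/2$, a subset of $B(n/2)$ with mutual distances greater than $2sn$ has $O(s^{-\alpha})$ points.

It also follows that Lemma 3 applies with $R=n/50$ and $K=100^3$. Put
$$X=\{g:\ell(g)\le t\},\qquad G_0=\langle X\rangle,\qquad H=\{g:\ell(g)=0\}.$$
The subgroup $H$ fixes every $f\in F$, and $Ho\subset B(n/4)$ by Lemma 3(a).

**Step 1: $G_0$ is $tn$-dense.** For $|g|\le R$ and $f\in F$, the function $gf$ is supported in $B(n/2)$, bounded by $O(1)$, and $O(1/n)$-Lipschitz for $d$. By (P), $B(n/2)$ has a $2t^2n$-net of size $O(t^{-2\alpha})$. Classify the elements $g$ with $|g|\le R$ by the values of the functions $gf$ on this net, rounded to multiples of $t^2$. The number of classes is at most an integer $Q$ depending only on $t$.

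If $g$ and $h$ are in the same class, then $\ell(g^{-1}h)\ll t^2$, so $g^{-1}h\in X$. Thus $\{g:|g|\le R\}$ meets at most $Q$ left cosets of $G_0$. Being symmetric, it also meets at most $Q$ right cosets. So $B(R)$ meets at most $Q$ orbits of $G_0$.

As $n$ is large, $Q\le\min\{R,tn\}$. The function $d(\cdot,G_0o)$ is constant on orbits. If it took the value $Q$, we could translate a shortest path to start at $o$, and it would take all the values $0,\dots,Q$ on $B(R)$. This is impossible, so $G_0$ is $tn$-dense.

If $G_0=H$, the trivial subgroup is $n$-dense and we are done. Assume from now on that $G_0\ne H$.

**Step 2: a central element with a long orbit.** Choose $z\in X$ with $\ell(z)$ positive and as small as possible. Let $g\in X$. Lemma 3(b) gives $[h,g]\in H$ for every $h\in H$. Since $t$ is small, it also gives $\ell([z,g])<\ell(z)$, so $[z,g]\in H$. Hence $H$ is normal in $G_0$, and $z$ is central in $G_0$ modulo $H$. In particular, $N=\langle z\rangle H$ is normal in $G_0$.

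For $y\in G_0$, $f\in F$ and $k\ge1$, centrality modulo $H$ gives
$$|f(z^kyo)-f(yo)|=|f(yz^ko)-f(yo)|\ll|z^k|/n.$$
Every vertex is within $tn$ of some $yo$, so $|f(z^kx)-f(x)|\ll|z^k|/n+t$ for all $x\in V$. The left side is supported on a set of measure at most $2K$. Hence
$$\ell(z^k)\ll|z^k|/n+t.$$
Together with Lemma 3(a) and (c), this shows that for a large enough constant $C$,
$$Ct\le k\ell(z)\le c\quad\Longrightarrow\quad 3tn<|z^k|\le n/4.$$
Since $0<\ell(z)\le t$, we can pick $k$ with $Ct\le k\ell(z)\le(C+1)t$. The points $z^{jk}o$ with $0\le j\le c/((C+1)t)$ then form a set
$$Z\subset No\cap B(n/4),\qquad |Z|\gg1/t,$$
with mutual distances greater than $3tn$.

**Step 3: the quotient grows more slowly.** Let $\Gamma'$ be the graph whose vertices are the $N$-orbits in $G_0o$, with base vertex $No$. Two distinct orbits are adjacent if their distance in $\Gamma$ is at most $3tn$. In that case every point of either orbit is within $3tn$ of the other orbit, so $\Gamma'$ is locally finite. It is connected by Step 1, since $2tn+1\le3tn$. The group $G_0$ acts transitively on it. Write $\beta'$ for its growth function.

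Let $Y$ be a maximal set of pairwise non-adjacent vertices in the ball of radius $n'$ in $\Gamma'$. Then $\beta'(n')\le|Y|\beta'(1)$. Write each member of $Y$ as $Nyo=yNo$, with $y\in G_0$ and $|y|\le3tnn'=n/4$. The corresponding sets $yZ$ together form $|Y||Z|$ points of $B(n/2)$ with mutual distances greater than $3tn$. By (P), $|Y|\ll t^{1-\alpha}$. Since $\alpha'>\alpha-1$, for small $t$ we get
$$\beta'(n')\le\delta(\alpha')\,(n')^{\alpha'}\beta'(1).$$

By induction there is a cyclic subgroup $\Lambda'\le G_0$ that is $n'$-dense in $\Gamma'$, and is trivial if $\alpha<2$. Every vertex of $\Gamma$ is within $tn+n/4$ of $\Lambda'No=\Lambda'\langle z\rangle Ho$. It is therefore within $tn+n/2\le n$ of $\Lambda'\langle z\rangle o$.

If $\alpha<2$, take $\Lambda=\langle z\rangle$, with the trivial subgroup in place of $H$. Otherwise take $\Lambda=\Lambda'N$. Then $\Lambda/H$ is generated by a cyclic group and a central element, so it is abelian. ∎

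## 4. Proof of Theorem 2

Constants in this section depend only on $\alpha$. Put $D=\lfloor\alpha\rfloor\in\{1,2\}$ and $\delta=\delta(\alpha)$, and take $\varepsilon<\delta$.

**Choice of scale.** Let $m$ be the least positive integer such that $\beta(j)\le\delta j^\alpha\beta(1)$ for all integers $j\in[m,n]$. Then $2\le m\le n$, and $\beta(m)\ge\beta(m-1)>\delta(m/2)^\alpha\beta(1)$. Consequently
$$\beta(j)\le8(j/m)^\alpha\beta(m)\qquad(m\le j\le n),\tag{6}$$
and $n/m\ge\frac12(\delta/\varepsilon)^{1/\alpha}$. By choosing $\varepsilon$ small, we may assume that $n/m$ exceeds any given constant.

Apply Proposition 4 at scale $m$ to get $H\trianglelefteq\Lambda$. Put $\Omega=HB(3m)$, so that $B(3m)\subset\Omega\subset B(4m)$. Take a maximal subset of $B(12m)$ with mutual distances greater than $2m$. It has $k\le\beta(13m)/\beta(m)\ll1$ points, each within $m$ of $\Lambda o$. So there are $a_1,\dots,a_k\in\Lambda$ with $|a_i|\le13m$ and
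$$B(12m)\subset a_1\Omega\cup\dots\cup a_k\Omega.\tag{7}$$

For $w\in\mathbb Z^k$ write $a^w=a_1^{w_1}\cdots a_k^{w_k}$. Since $\Omega$ is $H$-invariant and $\Lambda/H$ is abelian, $a^va^w\Omega=a^{v+w}\Omega$. The $m$-neighbourhood of $\Omega$ lies in $B(12m)$. By (7) and induction on $j$, every vertex of $B(jm)$ therefore lies in some $a^w\Omega$ with $w\in\mathbb Z_{\ge0}^k$ and $\sum_i w_i\le j$.

**Any $D+1$ of the generators satisfy a short relation.** Let $T=4k^3$, and let $M$ be a large constant multiple of $T$. Fix $J\subset\{1,\dots,k\}$ with $|J|=D+1$. Consider the vectors $v$ supported on $J$ with entries in $\{0,T,2T,\dots,M\}$. There are more than $(M/T)^{D+1}$ of them. Each set $a^v\Omega$ has at least $\beta(m)$ points and lies in $B(43Mm)$, which has $O(M^\alpha\beta(m))$ points by (6).

Since $D+1>\alpha$, two of these sets meet when $M$ is large enough. Subtracting their exponents gives a vector $v_J$ supported on $J$, with $T\le\|v_J\|_\infty\le M$, such that both sets $a^{\pm v_J}\Omega$ meet $\Omega$. Hence
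$$a^{\pm v_J}\Omega\subset B(12m).\tag{8}$$

For a uniformly random $\omega\in[1,2]^k$, the probability that $|\omega\cdot v_J|\le2$ is at most $4/T=k^{-3}$. There are fewer than $k^3$ sets $J$. So we can fix $\omega$, and the signs of the $v_J$, such that $\omega\cdot v_J>2$ for every $J$.

**The exchange argument.** Let $r\ge n$ and $x\in B(r)$. Among the vectors $w\in\mathbb Z_{\ge0}^k$ with $x\in a^w\Omega$, choose one minimising $\omega\cdot w$. Then $\sum_iw_i\le2\lceil r/m\rceil$.

At most $D$ entries of $w$ are $M$ or larger. Otherwise $w-v_J$ has nonnegative entries for some $J$. By (7) and (8), we would then have $x\in a^{w-v_J+e_i}\Omega$ for some standard basis vector $e_i$. This contradicts minimality, since $\omega\cdot v_J>2\ge\omega_i$.

Put $q=\lfloor n/(17km)\rfloor$, which we may assume is at least $M$. Write $w=qw'+w''$ with $0\le w''_i<q$. Then $a^{w''}\Omega\subset B(13kqm+4m)\subset B(n)$, so $x\in a^{qw'}B(n)$. The vector $w'$ has at most $D$ nonzero entries, each $O(r/n)$. Thus $B(r)$ is covered by $O((r/n)^D)$ translates of $B(n)$. ∎

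## 5. From growth to escape probability

Constants are now absolute, and $G=\operatorname{Aut}(\Gamma)$. We use two standard facts.

**Dirichlet's principle** [5, Chapter 2]. Let $\mathcal E(f)$ be the sum of $(f(x)-f(y))^2$ over the edges $xy$. If $V\setminus Y$ is finite and $x\notin Y$, then
$$\Delta\,\mathbb P[x\to Y]=\min\{\mathcal E(f):\ f\colon V\to[0,1],\ f(x)=1,\ f|_Y=0\}.\tag{9}$$

**The mass-transport principle** [5, §8.2]. There is a function $\nu\colon V\to(0,\infty)$, the Haar measure of the vertex stabiliser, with the following properties. The ratio $\nu(x)/\nu(y)$ is invariant under the diagonal action of $G$. Every diagonally invariant $\Phi\colon V^2\to[0,\infty)$ satisfies
$$\sum_x\Phi(x,y)=\sum_x\Phi(y,x)\frac{\nu(x)}{\nu(y)}.\tag{10}$$

Define $\tau\ge0$ by $e^\tau=\max_{x\sim y}\nu(x)/\nu(y)$. By transitivity, every vertex $x$ has a neighbour $y$ with $\nu(y)=e^{-\tau}\nu(x)$. In particular, $\tau=0$ if $\Gamma$ is finite.

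For $r\ge1$ put
$$\Sigma(r)=\sum_{j\ge0:\ 2^j\le r}\frac{4^j}{\beta(2^j)},$$
and note that $\Sigma(2r)\le5\Sigma(r)$.

**Lemma 5.** *For integers $1\le r<L$ we have $\mathbb P[o\to V\setminus B(r)]\gg1/(\Delta\Sigma(r))$. If $\Gamma$ is finite, then $\mathbb P[x\to y]\gg1/(\Delta\Sigma(L))$ for all $x\ne y$.*

*Proof.* Let $o=\gamma_0,\gamma_1,\dots,\gamma_T$ be any random path, with pauses allowed, and let $p_t=\max_y\mathbb P(\gamma_t=y)$. Let $\theta_t(\xi)$ be the probability that step $t$ crosses the edge $\xi$. Then $\sum_\xi\theta_s(\xi)\le1$ and $\theta_t(\xi)\le2p_t$, so
$$\sum_\xi\Big(\sum_t\theta_t(\xi)\Big)^2\le2\sum_{s\le t}\sum_\xi\theta_s(\xi)\theta_t(\xi)\le4\sum_{t=1}^Ttp_t.$$
Telescoping along the path and applying Cauchy–Schwarz gives
$$|f(o)-\mathbb Ef(\gamma_T)|^2\le4\,\mathcal E(f)\sum_{t=1}^Ttp_t.\tag{11}$$

We build a path in stages $j=0,1,\dots,J$. Stage $j$ lasts $2^j$ steps. It chooses a uniform point in the ball of radius $2^j$ about the current position, follows a uniformly chosen geodesic to that point, and waits there. At the end of stage $j$ we have $p_t\le1/\beta(2^j)$. In particular, $p_1=1/\beta(1)$.

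Suppose $j\ge1$ and $2^j\tau\le1$. Let $\Phi(x,y)$ be the probability that stage $j$, started at $x$, is at $y$ after a given number of steps. By (10), $\sum_x\Phi(x,y)\le e^{2^j\tau}\le e$. Hence $p_t\le e/\beta(2^{j-1})$ throughout stage $j$, that is, for $2^j\le t<2^{j+1}$. Summing over the stages,
$$\sum_ttp_t\ll\Sigma(2^J)\qquad\text{if }J=0\text{ or }2^J\tau\le1.\tag{12}$$

If $\Gamma$ is finite, take the least $J$ with $2^J\ge L$. The endpoint is then uniform on $V$. By (11), (12) and transitivity, $|f(x)-\bar f|^2\ll\mathcal E(f)\Sigma(L)$ for every vertex $x$, where $\bar f$ is the mean of $f$. With (9), this proves the second assertion. It also proves the first when $L\le4r$, since then $\Sigma(L)\ll\Sigma(r)$.

Now suppose $L>4r$. Then $\beta(4r)\ge2\beta(r)$, since $B(4r)$ contains two disjoint balls of radius $r$. Let $f\colon V\to[0,1]$ vanish outside $B(r)$, with $f(o)=1$. Take the least $J\ge0$ such that $2^J\ge4r$ or $2^{J+1}\tau>1$. Then (12) applies and gives $\sum_t tp_t\ll\Sigma(r)$.

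If $2^J\ge4r$, then $\mathbb Ef(\gamma_T)\le\beta(r)/\beta(2^J)\le1/2$.

Otherwise $\tau>2^{-J-1}$. Extend the path by repeatedly moving to a uniformly chosen neighbour at which $\nu$ is smaller by the factor $e^{-\tau}$. By (10), each such step gives $p_{t+1}\le e^{-\tau}p_t$. The extra steps therefore add at most
$$\frac1{\beta(2^J)}\sum_{i\ge1}(2^{J+1}+i)e^{-\tau i}\ll\frac{4^J}{\beta(2^J)}\ll\Sigma(r)$$
to $\sum_t tp_t$. Since $\nu$ tends to zero along the extension, after enough steps the endpoint lies outside $B(r)$, and $\mathbb Ef(\gamma_T)=0$.

In both cases (11) gives $\mathcal E(f)\gg1/\Sigma(r)$, and (9) completes the proof. ∎

## 6. Proof of Theorem 1

**Lower bounds.** Apply Theorem 2 with $\alpha=5/2$. For each integer $1\le n\le r$, either $\beta(n)\gg n^{5/2}\beta(1)$ or $\beta(n)\gg(n/r)^2\beta(r)$. In both cases
$$\frac{n^2}{\beta(n)}\ll\frac1{\Delta\sqrt n}+\frac{r^2}{\beta(r)}.$$
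Sum over $n=2,4,8,\dots$ up to $r$, and add the term $1/\beta(1)$. This gives
$$\Sigma(r)\ll\frac1\Delta+\frac{r^2\log r}{\beta(r)}.\tag{13}$$
Lemma 5 now yields the lower bound in (a).

For (b), take $r=L$. If $L\ge9$, then (1) gives $|V|/\Delta\ge L/3\ge\sqrt L$, so we may replace $\log L$ by $\log(|V|/\Delta)$ in (13). If $L<9$, then $\Sigma(L)\ll1/\Delta$ directly. In either case Lemma 5 yields the lower bound in (b).

**Upper bounds.** The function $f=(1-d(o,\cdot)/(r+1))_+$ vanishes outside $B(r)$ and has $\mathcal E(f)\le\Delta\beta(r)/(r+1)^2$. By (9), this gives the upper bound in (a). Taking $r=L-1$ and a vertex $y$ at distance $L$ from $o$ gives the upper bound in (b). ∎

Two other results of [9] follow at once.

**The gap at zero** [9, Corollary 1.3]. Let $\Gamma$ be infinite. If the hypothesis of Theorem 2 with $\alpha=5/2$ fails for every $n$, then $\Sigma(r)\ll1/\Delta$ for all $r$. By Lemma 5, the probability of never returning is then at least an absolute positive constant. Otherwise $\Gamma$ has at most quadratic growth, and is recurrent by the Nash-Williams criterion [5, Chapter 2].

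**The subquadratic case** [9, Theorems 1.4 and 1.9]. Suppose $\beta(r)\le r^{2-\eta}$ with $0<\eta<1$. Theorem 2 with $\alpha=2-\eta$ gives $n^2/\beta(n)\ll_\eta n^\eta+nr/\beta(r)$ for $n\le r$. Summing over powers of two gives $\Sigma(r)\ll_\eta r^2/\beta(r)$. Lemma 5 then gives the lower bounds $\gg_\eta\beta(r)/(\Delta r^2)$ in (a) and, when $r=L$, $\gg_\eta|V|/(\Delta L^2)$ in (b).
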